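\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\block}{\mathscr{B}}
\newcommand{\cell}{\mathscr{C}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\tsq}{{\sf sq}}
\newcommand{\thex}{{\sf hex}}
\newcommand{\trec}{{\sf rec}}
\newcommand{\tkl}{{\sf kl}}

\title{The cusp sections of hyperbolic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which closed flat $3$-manifolds, connected or not, form the entire cusp section of a connected finite-volume hyperbolic four-manifold. If the four-manifold need not be orientable, all of them do: this is the Farrell--Zdravkovska conjecture for flat $3$-manifolds, in its unoriented form. An oriented flat $3$-manifold is the cusp section of an oriented hyperbolic four-manifold if and only if its $\eta$-invariant is an integer, so the obstruction of Long and Reid is the only one.

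The proof is constructive. It also produces an orientable one-cusped hyperbolic four-manifold of minimal volume.
\end{abstract}

\maketitle

\section*{Introduction}
All hyperbolic manifolds in this paper are complete and have finite volume. A non-compact one is the interior of a compact manifold whose boundary, the \emph{cusp section}, is a closed flat manifold with one component for each cusp.

Hamrick and Royster \cite{HR} proved that every closed flat manifold is a boundary. Farrell and Zdravkovska \cite{FZ} then conjectured that it is always the cusp section of a hyperbolic manifold. Every connected flat manifold does appear as \emph{one component} of some cusp section \cite{N, LRall, McR}, and the conjecture holds if constant curvature is relaxed to pinched negative curvature \cite{On}. However, Long and Reid \cite{LR} showed that an oriented hyperbolic four-manifold $M$ with cusp section $F$ has signature
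\begin{equation} \label{LR:eqn}
\sigma(M) = -\eta(F),
\end{equation}
and there are flat $3$-manifolds whose $\eta$-invariant is not an integer. Their result leaves two questions open. Is this the only obstruction in dimension four? And is there any obstruction if, as in the theorem of Hamrick and Royster, we do not ask $M$ to be orientable?

Recall that there are ten connected closed flat $3$-manifolds up to diffeomorphism \cite[Section 3.5]{W}. The orientable ones are the torus bundles $E_1,\ldots,E_5$, with monodromies of order $1,2,3,4,6$, and the Hantzsche--Wendt manifold $E_6$, which has holonomy $\matZ_2^2$. Their $\eta$-invariants do not depend on the flat metric, and equal respectively
$$0, \quad 0, \quad \pm\tfrac 23, \quad \pm 1, \quad \pm \tfrac 43, \quad 0,$$
see \cite{Ou} and \cite[Section 2]{KRT}. The non-orientable ones $B_1,\ldots,B_4$ are distinguished by their first homology groups $\matZ^2\oplus\matZ_2$, $\matZ^2$, $\matZ\oplus\matZ_2^2$ and $\matZ\oplus\matZ_4$.

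Kolpakov and Martelli \cite{KM} built the first hyperbolic four-manifolds with one cusp, and realised $E_1$ as a cusp section. Later constructions \cite{S, KS1, KS2, RT2} realised $E_2$, $B_1$ and $B_2$; see \cite{CR} for a recent account. Each of the ten types also occurs in a manifold whose cusps are all of that type, but whose number of cusps is not prescribed \cite{FKS, Ri, CR}. We answer both questions here.

\begin{teo} \label{unoriented:teo}
Every non-empty closed flat $3$-manifold, connected or not, is diffeomorphic to the cusp section of a connected, possibly non-orientable, hyperbolic four-manifold.
\end{teo}

\begin{teo} \label{oriented:teo}
A non-empty closed oriented flat $3$-manifold $F$, connected or not, is orientation-preservingly diffeomorphic to the cusp section of a connected oriented hyperbolic four-manifold if and only if $\eta(F)\in\matZ$.
\end{teo}

\begin{cor}
Each of the ten connected flat $3$-manifolds is the cusp section of a one-cusped hyperbolic four-manifold. The four-manifold can be chosen orientable precisely for $E_1$, $E_2$, $E_4$ and $E_6$.
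\end{cor}

The growth rate found in \cite{KM} for a fixed number of cusps persists when we fix the whole cusp section.

\begin{teo} \label{count:teo}
Let $F$ be a non-empty closed flat $3$-manifold. There is a constant $C>1$ such that, for all large $V$, at least $C^{V\ln V}$ pairwise non-homeomorphic connected hyperbolic four-manifolds of volume at most $V$ have cusp section $F$. If $F$ is oriented and $\eta(F)\in\matZ$, the same holds for oriented four-manifolds.
\end{teo}

A hyperbolic four-manifold has volume $\frac{4\pi^2}3\chi$, so the minimal volume is $\frac{4\pi^2}3$. The one-cusped manifolds of this volume found by Ratcliffe and Tschantz \cite{RT2} are all non-orientable. One step in our proof is the following.

\begin{teo} \label{minimal:teo}
There is an orientable hyperbolic four-manifold of volume $\frac{4\pi^2}3$ with one cusp. Its cusp section is $E_4$ and its signature is $\pm1$.
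\end{teo}

A manifold with the same volume and signature, and with three cusps, was found by computer in \cite{KRT}.

Let us outline the argument. The usual way to modify the cusps of a four-manifold is to cut it along a geodesic hypersurface and then re-glue it, possibly after inserting a new piece: this is how the mutations of \cite{KM, KS2} and the flowers of \cite[Section 3]{KM} work. Such operations are hard to control, because the hypersurface has several cusps and the inserted piece usually brings cusps of its own. Our main tool is a piece, called a \emph{switch}, that has neither defect. Its only effect is to cut the cusp section along two chosen flat surfaces and to re-glue them crosswise.

It is easy to build a switch with some unwanted extra cusps. To remove them, we pass to a covering that contains arbitrarily many switches but only boundedly many extra cusps, and we spend the spare switches on absorbing those cusps. With switches available, we can merge and split cusps freely, and the theorems reduce to a short list of explicit examples.

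We control only the diffeomorphism type of the cusp section, and not its flat metric. The examples use four-dimensional polytopes, and we make no claim about the conjecture in higher dimensions.

\subsection*{Structure of the paper}
Section \ref{blocks:section} describes four building blocks, and Section \ref{switches:section} assembles them into switches. In Section \ref{one:section} we realise the connected flat $3$-manifolds and prove Theorem \ref{minimal:teo}. The other three theorems are proved in Section \ref{proofs:section}.

\section{The building blocks} \label{blocks:section}
We fix some terminology and then introduce four manifolds with geodesic boundary. Their cusps are based on a square torus, a hexagonal torus, a rectangular torus and a Klein bottle.

\subsection{Pieces and blocks}
A \emph{piece} is a hyperbolic four-manifold, not necessarily connected, with possibly empty totally geodesic boundary. Its boundary components are its \emph{ports}. A cusp of a piece is
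\begin{itemize}
\item a \emph{strand}, if its section is $S\times[-l,l]$ for a connected closed flat surface $S$;
\item a \emph{cap}, if its section is the quotient of $S\times[-l,l]$ by $(q,z)\mapsto(\tau(q),-z)$, where $\tau$ is a free isometric involution of $S$;
\item \emph{closed}, if its section has no boundary.
\end{itemize}
We choose the sections of all strands and caps so that their boundary surfaces have the same small area. A strand joins two cusps of the boundary, and induces an isometry between their sections. If we glue two ports by an isometry, or fold one port onto itself by a free isometric involution, then the sections match up and the result is again a piece. We often identify a cusp with its section.

Let $G(S)$ be the group of isotopy classes of isometries of $S$, and let $S_h$ be the mapping torus of $h\in G(S)$. If $S$ is an oriented torus and $h$ is a rotation by $\theta$, we write $T(\theta)$ for $S_h$ with the product orientation. The angle is unchanged if we reverse the orientations of both the fibre and the base. The mirror image of $T(\theta)$ is $T(-\theta)$.

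\begin{defn} \label{block:defn}
A \emph{block} is a connected piece $\block$, whose ports are all isometric to one manifold $N$ with at least two cusps, such that:
\begin{enumerate}
\item every cusp of $\block$ is a strand joining two distinct ports, and no two strands join the same pair of ports;
\item the isometries of $N$ act transitively on its cusps;
\item if $S$ is the section of a cusp of $N$, every element of $G(S)$ is induced by an isometry of $N$.
\end{enumerate}
\end{defn}

We will construct a block $\block_t$, with ports $N_t$, for each \emph{type} $t\in\{\tsq,\thex,\trec,\tkl\}$.

\subsection{Colourings}
We use the colouring construction of \cite{V, DJ}. Let $P$ be a right-angled hyperbolic polytope and $\Gamma$ a finite group. Label some facets $f$ of $P$ with involutions $\lambda(f)\in\Gamma$, so that any $k$ labelled facets with a common point have labels generating $\matZ_2^k$, and so that the unlabelled facets are pairwise disjoint. The identifications $(q,g)\sim(q,g\lambda(f))$, for $q\in f$, turn $P\times\Gamma$ into a hyperbolic manifold. It has totally geodesic boundary, made of the unlabelled facets, and $\Gamma$ acts on it from the left.

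Consider the following three groups, each generated by involutions $\gamma_0,\gamma_1,\gamma_2,\gamma_3$ and a central involution $\rho$, with these further relations for all $i\neq j$:
$$\Gamma_\tsq\colon\ \gamma_i=\gamma_j; \qquad \Gamma_\trec\colon\ \gamma_i\gamma_j=\gamma_j\gamma_i; \qquad \Gamma_\tkl\colon\ \gamma_i\gamma_j=\rho\gamma_j\gamma_i.$$
Their orders are $4$, $32$ and $32$. Let $O$ be the regular ideal octahedron. Label four pairwise non-adjacent faces of $O$ with $\gamma_0,\ldots,\gamma_3$ and the other four with $\rho$. We obtain three cusped $3$-manifolds $N_\tsq$, $N_\trec$ and $N_\tkl$.

Each of them is a union of copies of the double $D$ of $O$ along the faces labelled $\rho$. The manifold $D$ has four boundary components, one annular cusp for each pair of them, and a reflection $\rho$ exchanging its two octahedra.

\subsection{The square block} \label{square:subsection}
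We recall some facts from \cite[Section 1]{KM}. The ideal right-angled $24$-cell $\cell$ has its vertices in the directions $\pm e_i\pm e_j$. Its facets are regular ideal octahedra, coloured green, red and blue, and facets of the same colour are disjoint. There is an incidence-preserving dictionary between $\cell$ and the hypercube. The green facets correspond to the cubes, the ideal vertices to the squares, and the red and blue facets to the even and odd vertices. The link of an ideal vertex is a cube with opposite faces of the same colour.

Label the red and blue facets with the two generators $r$ and $b$ of $\matZ_2^2$. The result is the orientable piece $\block_\tsq$ of Kolpakov and Martelli. It has a port isometric to $N_\tsq$ for each cube of the hypercube, and a strand for each square, so condition (1) holds. The six cusps of $N_\tsq$ correspond to the vertices of $O$, and their sections are $2\times2$ square tori. Every symmetry of $O$ lifts to $N_\tsq$. The generators of $\Gamma_\tsq$ act on each cusp as reflections in the two axes, and a suitable reflection of $O$ fixes a cusp and exchanges its axes. This gives (2) and (3), so $\block_\tsq$ is a block.

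\subsection{The hexagonal block}
We now use the ideal rectified $5$-cell $R$, as Kolpakov and Slavich did in \cite{KS1}. It is obtained by truncating the vertices of a four-simplex until every edge shrinks to an ideal vertex. It has a regular ideal tetrahedral facet for each vertex of the simplex, and a regular ideal octahedral facet for each facet of the simplex. The link of an ideal vertex is a right prism over an equilateral triangle, whose bases lie in tetrahedral facets.

Let $\Delta$ be a five-simplex with vertices $1,\ldots,6$. For each $i$, take two copies $R_i^+$ and $R_i^-$ of $R$, modelled on the facet of $\Delta$ opposite to $i$ and oriented like that facet in $\partial\Delta$. For $i\neq j$, glue $R_i^+$ to $R_j^-$ along the octahedral facet that corresponds to the common face of their models, respecting the vertex numbers. Call the result $\block_\thex$. The group $\Sym_6$ acts on it, and so does the orientation-preserving involution $\iota$ that exchanges the signs.

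\begin{prop}
The space $\block_\thex$ is an orientable block with six ports. The cusp sections of its ports are hexagonal tori, on which $\iota$ acts as a rotation by $\pi$.
\end{prop}
\begin{proof}
The polytopes around the triangle opposite to $\{i,j,k\}$ are, in cyclic order,
\begin{equation} \label{six:eqn}
R_i^+,\ R_j^-,\ R_k^+,\ R_i^-,\ R_j^+,\ R_k^-,
\end{equation}
so the total angle is $2\pi$. The tetrahedral facets are orthogonal to the octahedral ones, and form one port for each vertex of $\Delta$.

The eight prisms that correspond to an edge of $\Delta$ form a product $S\times[-l,l]$. The link of the edge in $\partial\Delta$ is the surface of a tetrahedron, and $S$ is its double covering branched at the four vertices. Thus $S$ is a hexagonal torus, and the deck transformation $\iota$ is a rotation by $\pi$. This proves (1), and (2) follows from the action of $\Sym_6$. The permutations fixing both ends of the edge induce reflections and rotations of order three on $S$. Together with $\iota$ they generate $G(S)$.
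\end{proof}

\subsection{The rectangular block and the Klein block} \label{torus:subsection}
Let $t\in\{\trec,\tkl\}$. Tessellate the torus $\mathbb T=\matR^4/4\matZ^4$, with coordinates $x_0,\ldots,x_3$, by unit hypercubes. The group
$$\Lambda=(2\matZ^4/4\matZ^4)\times\Gamma_t$$
acts on $\mathbb T$: the first factor by translations, $\gamma_i$ by changing the sign of $x_i$, and $\rho$ trivially. The quotient $\Lambda/\langle\rho\rangle$ permutes the hypercubes simply transitively.

Apply the dictionary of Section \ref{square:subsection} to the hypercube $[0,1]^4$. Label the green facets $x_i=0$ and $x_i=1$ of $\cell$ with $(0,\gamma_i)$ and $(2e_i,\gamma_i)$, which act as the reflections in these cubes. Label the blue facets with $\rho$, and leave the red ones unlabelled. Let $\block_t$ be the resulting piece. The group $\Lambda\rtimes\Sym_4$, where $\Sym_4$ permutes the indices, acts on both $\block_t$ and $\mathbb T$. By construction, $\block_t$ has:
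\begin{itemize}
\item a double of $\cell$ along its blue facets, for each hypercube of $\mathbb T$;
\item a copy of $D$ separating two such doubles, for each cube;
\item a port isometric to $N_t$, for each vertex with even coordinate sum;
\item a strand for each square, joining the ports at its two even corners.
\end{itemize}

\begin{prop}
The pieces $\block_\trec$ and $\block_\tkl$ are blocks.
\end{prop}
\begin{proof}
The $24$ vectors $\pm e_i\pm e_j$ are distinct and non-zero modulo $4$, which gives (1). The group $\Gamma_t\rtimes\Sym_4$ preserves the port at the origin and permutes its $24$ cusps transitively, which gives (2).

Consider the cusp of this port given by the square spanned by $e_i$ and $e_j$. Its section $S$ has natural coordinates $(x,y)$. The first measures the angle around the square, in units of $\frac\pi2$. The second equals $0$ and $1$ on the blue facets at $e_i$ and $e_j$, and $\rho$ acts as $(x,y)\mapsto(x,-y)$. A full turn around the square multiplies by the commutator of the other two generators $\gamma_k,\gamma_l$. Therefore $S$ is the quotient of $\matR^2$ by the maps
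$$(x,y)\mapsto(x,y+2),\qquad (x,y)\mapsto \begin{cases} (x+4,y) & {\rm if\ } t=\trec, \\ (x+4,-y) & {\rm if\ } t=\tkl. \end{cases}$$
For $t=\trec$ we get a torus, and $G(S)$ consists of the four maps $(\pm x,\pm y)$. For $t=\tkl$ we get a Klein bottle, and $G(S)$ is generated by $(-x,y)$ and $(x,1-y)$. In both cases $\rho$, $\gamma_k$ and the transposition $(i\,j)$ induce generators of $G(S)$.
\end{proof}

The next lemma will allow us to connect manifolds made from different blocks.

\begin{lemma} \label{D:lemma}
For $t\neq\tsq$, the block $\block_t$ contains a two-sided totally geodesic copy of $D$, orthogonal to the boundary, whose boundary components lie in four distinct ports. The reflection $\rho$ of $D$ extends to an isometric involution of $\block_t$ that preserves the sides of $D$. In each of the six strands joining these four ports, $D$ meets the surface $S$ in one non-separating geodesic.
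\end{lemma}
\begin{proof}
For $t=\trec,\tkl$ take the copy of $D$ given by any cube of $\mathbb T$, and the element $\rho\in\Lambda$. The geodesics are circles with $x$ constant.

For $t=\thex$ take the two octahedra that correspond to the face $\{1,2,3,4\}$ of $\Delta$. By (\ref{six:eqn}) they meet at angle $\pi$ along four triangles, and so they form a copy of $D$. It has $R_5^+,R_6^+$ on one side and $R_5^-,R_6^-$ on the other. The involution is the transposition $(5\,6)$.
\end{proof}

\section{Switches} \label{switches:section}
In this section we assemble copies of a block into a switch, and use it to modify cusp sections. Until Section \ref{walled:subsection} we fix one of the four blocks $\block$, with ports $N$, and a cusp $c_0$ of $N$ with section $S$.

\subsection{The operation} \label{operation:subsection}
\begin{defn}
A \emph{switch} is a connected piece $\Sigma$ with four ports $N_0^-,N_0^+,N_1^-,N_1^+$, each identified with $N$, whose cusps are exactly the following strands, for $j=0,1$:
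\begin{itemize}
\item for each cusp $c\neq c_0$ of $N$, one from the cusp $c$ of $N_j^-$ to the cusp $c$ of $N_j^+$;
\item one from the cusp $c_0$ of $N_j^-$ to the cusp $c_0$ of $N_{1-j}^+$.
\end{itemize}
Every strand must induce the identity, up to isotopy. The switch is \emph{oriented} if $\Sigma$ and $N$ are oriented so that $N_0^+,N_1^+$ inherit the orientation of $N$, and $N_0^-,N_1^-$ inherit the opposite one.
\end{defn}

A \emph{wall} in a piece $X$ is a two-sided totally geodesic copy of $N$ embedded in the interior of $X$. Take two disjoint co-oriented walls $W_0,W_1$ and isometries $f_j\colon N\to W_j$. To \emph{insert} a switch, we cut $X$ along both walls, and glue the negative and positive sides of $W_j$ to $N_j^-$ and $N_j^+$ via $f_j$. We also allow $W_0$ and $W_1$ to be two parallel copies of one wall, at distance zero. In that case two ports of $\Sigma$ are glued directly to each other.

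The cusp $f_j(c_0)$ determines a co-oriented surface $S^j$ in the cusp section of $X$. At all the other cusps of the walls, the insertion only adds a product region. So its effect on the cusp section is to cut along $S^0$ and $S^1$, and to glue the negative side of each to the positive side of the other, via $\varphi=f_1f_0^{-1}$ and its inverse.

By conditions (2) and (3) of Definition \ref{block:defn}, we may prescribe both the cusps $f_j(c_0)$ and the isotopy class of the isometry $\varphi$. Suppose that $X$ and $\Sigma$ are oriented, so that the co-orientations orient $S^0$ and $S^1$. If $\varphi$ preserves these orientations, we can choose $f_0$ and $f_1$ so that the new piece is oriented compatibly with $X$ and $\Sigma$. Here we use that each of our tori has a reflection, which extends to $N$ by (3).

Let $C$ be the cusp containing $S^0$. For $h\in G(S)$, let $C*h$ be the result of cutting $C$ along $S^0$ and re-glueing via $h$. We use three moves.
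\begin{itemize}
\item \emph{Merge.} If $S^1$ is a fibre of a cusp $S_h$ different from $C$, then $C\sqcup S_h$ becomes $C*h$. By changing $\varphi$ we may replace $h$ with any conjugate.
\item \emph{Split.} If $S^0$ and $S^1$ are parallel copies with the same co-orientation, the region between them closes up. Then $C$ becomes $(C*h^{-1})\sqcup S_h$, for any $h$ that we like.
\item \emph{Idle.} If $S^0$ and $S^1$ are parallel copies with opposite co-orientations, the region between them is turned around, and $C$ becomes $C*\varphi^{\pm2}$. We take $\varphi$ to be a reflection, so that the cusps do not change.
\end{itemize}
In the oriented setting, the idle move is compatible with the orientations, and so are the merges and splits in which $h$ is a rotation and $\varphi$ preserves orientations. In particular we can pass from $T(\alpha)\sqcup T(\beta)$ to $T(\alpha+\beta)$ and back, whenever $S$ has rotations by $\alpha$ and $\beta$.

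\subsection{The construction}
\begin{teo} \label{switch:teo}
There is a switch of each type. For the types $\tsq$ and $\thex$ there is an oriented switch.
\end{teo}
\begin{proof}
\emph{Step 1: separating the strands.}
Take a central copy of $\block$, call one of its ports the \emph{root}, and identify the root with $N$. To every port that is joined to the root by a strand, glue a further, outer copy of $\block$ by any isometry. Let $Y$ be the resulting piece. All its cusps are strands, and it is orientable if $\block$ is.

Call \emph{main} the strands of $Y$ that start at the root, and also the ports at which they end. By condition (1), each outer block contains exactly one main port, and exactly one main strand ends there.

Every other strand of $Y$ joins two distinct ports, of which at most one is main. This is clear for a strand contained in an outer block. A non-main strand that crosses the central block reaches two distinct ports of that block. If it continues into an outer block, it enters through the same port as the main strand, and so by (1) it cannot end at the main port.

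\emph{Step 2: many switches and few extra cusps.}
Assign to each port $P$ of $Y$, other than the root, a weight $w(P)\in\matZ\times\matZ_2$. The main port reached from $c_0$ has weight $(0,1)$, and the other main ports have weight $(0,0)$. The remaining ports have weights $(a,0)$, with pairwise distinct positive integers $a$. Let $m$ be the number of non-main strands, and let $p$ be a prime larger than $2m$ and than all the integers $a$.

For each $v\in\matZ_p\times\matZ_2$ take a copy $Y_v^-$ of $Y$ and a mirror copy $Y_v^+$, with roots $N_v^-$ and $N_v^+$. Glue each non-root port $P$ of $Y_v^-$ to the port $P$ of $Y^+_{v+w(P)}$ by the identity. We get a piece $X$, which is oriented if $Y$ is. Its ports form $p$ quadruples
$$N^-_{(k,0)},\quad N^+_{(k,0)},\quad N^-_{(k,1)},\quad N^+_{(k,1)} \qquad (k\in\matZ_p),$$
and the main strands connect each quadruple exactly as in a switch.

The other cusps of $X$ are closed, and we call them \emph{loops}. A loop runs back and forth through copies of one non-main strand of $Y$, with ends at ports $P$ and $P'$. As all the glueing maps are the identity, the loop is a product $S\times S^1$. The loops made from this strand correspond to the orbits of the translation by $w(P)-w(P')$ in $\matZ_p\times\matZ_2$. By Step 1 its first coordinate is non-zero, so there are at most two orbits. Hence $X$ has at most $2m<p$ loops. Moreover, every loop crosses a wall that comes from a non-main port, and no main strand crosses such a wall.

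\emph{Step 3: absorbing the loops.}
We keep the quadruple $k=0$ and fix one of its strands $s$. Let $W_0$ be the wall, coming from a main port, that $s$ crosses. No other main strand crosses $W_0$.

We now insert the other $p-1$ quadruples, one at a time, into $X$ itself. The description in Section \ref{operation:subsection} applies to such an insertion, provided that the strands of the inserted quadruple do not cross the two walls used.

Given a loop, let $W_1$ be a wall that it crosses and that comes from a non-main port. Insert a quadruple at $W_0$ and $W_1$ so as to merge the loop into $s$. The loop is a product, so the isometry induced by $s$ does not change. All the other cusps are unchanged too. Each of the two walls is replaced by two copies, which are not crossed by the strands of the unused quadruples, and either copy may be used in the later steps. We can therefore absorb all the loops. We insert the quadruples that are left at $W_0$, by idle moves. If $X$ is oriented, we make every insertion compatibly with the orientation.

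The final piece has four ports, and its cusps are exactly the strands of a switch. Each of its components has a cusp and hence a port. The strands link the four ports together, because $N$ has at least two cusps. So the piece is connected.
\end{proof}

\subsection{Connecting manifolds} \label{walled:subsection}
A \emph{walled manifold} is a cusped hyperbolic four-manifold without boundary, together with finitely many disjoint walls, of any of the four types, such that every cusp meets a wall. A cusp has type $t$ if it meets a wall of type $t$.

Inserting a switch in a walled manifold gives a walled manifold, in which the ports of the switch replace the walls used. As a switch is connected, an insertion never disconnects a component, and it unites the components containing $W_0$ and $W_1$.

A flat $3$-manifold is \emph{realisable} if it is the cusp section of a connected walled manifold. An oriented flat $3$-manifold is \emph{orientably realisable} if it is the oriented cusp section of a connected oriented walled manifold whose walls have types $\tsq$ and $\thex$ only.

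\begin{prop} \label{union:prop}
If $F_1$ and $F_2$ are both realisable, or both orientably realisable, then so is $F_1\sqcup F_2$.
\end{prop}
\begin{proof}
Let $M_1$ and $M_2$ realise $F_1$ and $F_2$, and choose cusps $C_1\subset M_1$ and $C_2\subset M_2$, of types $t$ and $u$. If $t=u$, split a product cusp off $C_1$ and merge it into $C_2$.

Otherwise, up to exchanging the indices, we have $t\neq\tsq$ and $u\neq\thex$. Take $D\subset\block_t$ and $\rho$ from Lemma \ref{D:lemma}, and let $P_0,\ldots,P_3$ be the ports that meet $D$. Let $Q$ be the quotient of $\block_t\times\Gamma_u$ by
$$(\rho(q),g)\sim(q,g\rho)\ \ {\rm for\ all\ } q, \qquad (q,g)\sim(q,g\gamma_i)\ \ {\rm for\ } q\in P_i.$$
This is a connected piece made of $|\Gamma_u|/2$ copies of $\block_t$. The copies of $D$ in $Q$ form a hypersurface isometric to $N_u$. It is two-sided because $\rho$ preserves the sides of $D$, so it is a wall of type $u$.

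The closed cusps of $Q$ come from the six strands that join the ports $P_i$, and all its other cusps are strands. The wall meets every closed cusp. By Lemma \ref{D:lemma} it cuts such a cusp into an annulus bundle over a circle with two boundary components, which is a product. Hence every closed cusp is a mapping torus with a fibre in the wall.

Let $M$ be the double of $Q$. Its walls are the ports of $Q$ and the two copies of $N_u$. The cusps of type $t$ are products. The cusps of type $u$ come in mirror pairs $S_h\sqcup S_{h^{-1}}$, and we merge each pair into a product. Finally, we merge all the products of type $t$ into $C_1$ and all those of type $u$ into $C_2$. Both types occur in $M$, so the result is connected, and its cusp section is $F_1\sqcup F_2$.

In the oriented case $t=\thex$ and $u=\tsq$. Then $Q$ is the double of $\block_\thex$ along four ports, so $M$ is orientable, and all the merges can be made compatibly with the orientations.
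\end{proof}

\section{Four-manifolds with one cusp} \label{one:section}
We show here that the ten connected flat $3$-manifolds are realisable. The first example needs no switches.

\subsection{A manifold of minimal volume}
Let $P$ be the right-angled hyperbolic four-polytope with ten facets and volume $\frac{\pi^2}{12}$, see \cite{RT, PV}. Colourings of $P$ were also used to build one-cusped manifolds in \cite{KS2}. Its facets $f_{ij}$ are indexed by the pairs in $\{1,\ldots,5\}$, and a set of facets has a common point if and only if their pairs intersect pairwise. It has five ideal vertices $v_1,\ldots,v_5$. The link of $v_m$ is a cube formed by the facets with $m\notin\{i,j\}$, in which disjoint pairs give opposite faces. The group $\Sym_5$ acts on $P$, and the transpositions are reflections.

Let $V$ be the $\matZ_2$-vector space with basis $p_1,p_2,p_3,p_4,y$. Leave the disjoint facets $f_{12}$ and $f_{34}$ unlabelled, and set
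$$\lambda(f_{i5})=p_i \quad (1\leqslant i\leqslant 4),\qquad \lambda(f_{ij})=y+p_i+p_j \quad (i\in\{1,2\},\ j\in\{3,4\}).$$
The eight labels are distinct and have odd weight, so any three are independent. The only four labelled facets with a common point have labels $p_1,\ldots,p_4$. We obtain a piece $X$ made of $32$ copies of $P$. We orient it by reversing the copies indexed by vectors of odd weight.

Write $u_1,\ldots,u_4,u_y$ for the coordinates of $u\in V$, and set
$$\alpha(u)=u_y+u_3+u_4,\qquad \beta(u)=u_y+u_1+u_2.$$

\begin{lemma}
The piece $X$ has two ports over $f_{12}$, distinguished by the value of $\alpha$, and two over $f_{34}$, distinguished by the value of $\beta$. Each is isometric to $N_\tsq$, in such a way that the two cusps over an ideal vertex of $P$ correspond to opposite vertices of $O$.
\end{lemma}
\begin{proof}
By symmetry it suffices to consider $f_{12}$. This is a right-angled bipyramid over the ideal triangle $v_3v_4v_5$. For $m=3,4,5$, its upper faces have labels $a_m=\lambda(f_{1m})$ and its lower faces have labels $b_m=a_m+\delta$, where $\delta=p_1+p_2$. The vectors $a_3,a_4,a_5,\delta$ are a basis of $\ker\alpha$. So there are two isometric ports, and the bipyramids in one of them are indexed by
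$$\textstyle \sum k_ma_m+\varepsilon\delta=\sum k_mb_m+\big(\varepsilon+\sum k_m\big)\delta, \qquad k_m,\varepsilon\in\matZ_2.$$
Each half of a bipyramid is an orthant of $O$. The upper halves with a given $\varepsilon$ form an octahedron $O_\varepsilon$, and the lower halves with a given $\varepsilon'=\varepsilon+\sum k_m$ form an octahedron $O'_{\varepsilon'}$. The face $(k_3,k_4,k_5)$ of $O_\varepsilon$ is glued by the identity to the same face of $O'_\varepsilon$ if $\sum k_m=0$, and of $O'_{\varepsilon+1}$ otherwise. This is the glueing that defines $N_\tsq$.
\end{proof}

Let $\tau$ be the transposition $(1\,2)$, acting on $V$ by exchanging $p_1$ and $p_2$. Set $w=y+p_3+p_4$. The labelling is $\tau$-equivariant, so
$$j(q,u)=(\tau q,\ \tau u+w)$$
is an isometric involution of $X$. It preserves the orientation, because $\tau$ is a reflection and $w$ has odd weight.

\begin{lemma}
The involution $j$ is free.
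\end{lemma}
\begin{proof}
If $(q,u)$ is fixed, then $\tau q=q$, and $w$ lies in the span of $\delta$ and of the labels at $q$. The facets containing $q$ give a $\tau$-invariant family of pairwise intersecting pairs. The labelled pairs in such a family all contain $3$, or all contain $4$, or all contain $5$. The span is then contained in one of
$$\langle \delta,\ p_3,\ y+p_1\rangle,\qquad \langle \delta,\ p_4,\ y+p_1\rangle,\qquad \langle p_1,p_2,p_3,p_4\rangle,$$
and none of these contains $w$.
\end{proof}

The functionals $\alpha$ and $\beta$ are $\tau$-invariant and $\alpha(w)=\beta(w)=1$. So $j$ exchanges the two ports over each unlabelled facet, and $X/j$ is an orientable piece with two ports. We identify them with the port $N'$ over $f_{12}$ where $\alpha=0$, and the port $N''$ over $f_{34}$ where $\beta=0$.

\begin{lemma}
The cusps of $X/j$ are the following six strands:
\begin{itemize}
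\item two that join the cusps of $N'$ over $v_5$ to those of $N''$ over $v_5$;
\item for $m=3,4$, one that joins the two cusps of $N'$ over $v_m$;
\item two that join the cusps of $N''$ over $v_1$ to those of $N''$ over $v_2$.
\end{itemize}
\end{lemma}
\begin{proof}
The facets $f_{12}$ and $f_{34}$ are opposite at $v_5$, which gives the first item.

At $v_4$ the facet $f_{12}$ is opposite to $f_{35}$, whose label is $p_3$. The other four labels span $U=\langle p_1,p_2,y+p_3\rangle$. The boundary tori over $v_4$ correspond to the four cosets of $U$, and two strands of $X$ join each $u+U$ to $u+p_3+U$. The involution $j$ sends $u+U$ to $u+p_4+U$, so it exchanges these two strands. The same argument applies to $v_3$, and the second item follows.

Similarly, $X$ has two strands over $v_1$ and two over $v_2$. Each has exactly one end on $N''$, because $\beta(p_1)=\beta(p_2)=1$. The involution $j$ carries the other end to $N''$ and exchanges $v_1$ with $v_2$. This gives the last item.
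\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal:teo}]
By Section \ref{square:subsection}, every symmetry of $O$ lifts to $N_\tsq$, both to an orientation-preserving and to an orientation-reversing isometry. Hence we can glue $N'$ to $N''$ by an orientation-reversing isometry that sends the cusps over $v_5,v_3,v_4$ to those over $v_1,v_2,v_5$, respectively. We get an orientable manifold $M$ of volume $16\cdot\frac{\pi^2}{12}=\frac{4\pi^2}3$, so $\chi(M)=1$.

Name the cusps of the resulting wall as in $N''$. Each cusp over $v_5$ is joined by a strand to one over $v_1$, and that one is joined to one over $v_2$. This gives two chains. The remaining two strands join the ends of these chains over $v_5$ and their ends over $v_2$. The six strands thus form a single cycle, and $M$ has one cusp. Its section $F$ is the mapping torus of a rotation of a square torus, so it is $E_1$, $E_2$ or $E_4$. In all three cases $b_0(F)+b_1(F)$ is even.

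Let $\overline M$ be the compact manifold with interior $M$. With real coefficients, we have an exact sequence
$$0\to H_4(\overline M,F)\to H_3(F)\to H_3(\overline M)\to H_3(\overline M,F)\to H_2(F)\to H_2(\overline M)\to I\to0,$$
where $I\subset H_2(\overline M,F)$ has dimension equal to the rank of the intersection form. By duality, it gives
$$\chi(M)\equiv\sigma(M)+b_0(F)+b_1(F) \pmod 2.$$
So $\sigma(M)$ is odd. By (\ref{LR:eqn}) we conclude that $F=E_4$ and $\sigma(M)=\pm1$.
\end{proof}

Taking both orientations of $M$, we get the following.

\begin{cor} \label{E4:cor}
The manifolds $T(\pm\frac\pi2)$ are orientably realisable, with a cusp of type $\tsq$.
\end{cor}

\subsection{The Hantzsche--Wendt manifold}
\begin{prop} \label{E6:prop}
The manifold $E_6$, with either orientation, is orientably realisable.
\end{prop}
\begin{proof}
Let $g$ be the symmetry of $\cell$ that fixes $(1,1,0,0)$ and acts as $-1$ on its orthogonal complement:
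$$g(a,b,c,d)=(b,a,-c,-d).$$
It preserves the colours and reverses the orientation. Its fixed set is the geodesic between the ideal vertices $\pm(1,1,0,0)$, which lies in the interior of $\cell$. Therefore $(q,u)\mapsto(gq,u+r)$ is a free orientation-preserving involution of $\block_\tsq$. It preserves no port, and it preserves only the two strands at $\pm(1,1,0,0)$.

The map $g$ acts on the cube at each of these two vertices as the central symmetry, and $r$ acts on the strand as the reflection in a red face. So the involution exchanges the ends of the strand, and acts on the torus $\matR^2/2\matZ^2$ as the glide reflection $(x,y)\mapsto(x+1,1-y)$. The quotient is an orientable piece with four ports, two caps and eleven strands.

Pair the ports by orientation-reversing isometries, and take them as walls. One cusp is now the union of the two caps and of some strands. All the others are mapping tori, and we merge them into the first. The axes of the two glide reflections are then either parallel or perpendicular. If they are parallel, we also merge in the cusp of a manifold from Corollary \ref{E4:cor}, and they become perpendicular. The only cusp is then orientable and its holonomy contains two distinct half-turns, so it is $E_6$. Reversing the orientation of the four-manifold gives the other orientation of $E_6$.
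\end{proof}

\subsection{Bundles with hexagonal fibre}
\begin{prop} \label{hex:prop}
Let $k_1,\ldots,k_m$ be integers whose sum is divisible by $3$, with $m\geqslant1$. Then $T(\frac{k_1\pi}3)\sqcup\cdots\sqcup T(\frac{k_m\pi}3)$ is orientably realisable.
\end{prop}
\begin{proof}
The double of $\block_\thex$ is an oriented walled manifold with fifteen cusps $T(0)$. If we twist the glueing at one port by $\iota$, five of them become $T(\pi)$. By merging all the cusps we obtain one-cusped manifolds with sections $T(0)$ and $T(\pi)$. The sum of the angles $\frac{k_i\pi}3$ is $0$ or $\pi$ modulo $2\pi$, so we conclude by splitting one of these cusps $m-1$ times.
\end{proof}

\begin{prop} \label{E3:prop}
The manifolds $E_1$, $E_2$, $E_3$, $E_5$ and $B_2$ are realisable.
\end{prop}
\begin{proof}
We have just realised $T(\theta)$ for $\theta=0,\pi$, with a cusp of type $\thex$. Split it into $T(\theta+\frac{2\pi}3)\sqcup T(-\frac{2\pi}3)$. The rotations by $\pm\frac{2\pi}3$ are conjugate in $G(S)$ by a reflection. Ignoring orientations, we may therefore merge the two cusps into $T(\theta+\frac{4\pi}3)$. This is $E_3$ for $\theta=0$ and $E_5$ for $\theta=\pi$.

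Now double $\block_\thex$ and twist the glueing at the port $1$ by the transposition $(5\,6)$. Three cusps have a reflection as monodromy, and all the others are products. Merging them all gives the mapping torus of a reflection. Every reflection of the hexagonal lattice exchanges the two vectors of some basis, so the first homology of this mapping torus is $\matZ^2$, and it is $B_2$.
\end{proof}

\subsection{The remaining non-orientable manifolds}
For the last cases we use a port with three cusps. Let $t\in\{\trec,\tkl\}$ and keep the notation of Section \ref{torus:subsection}. Let $c\in\Sym_4$ be the cycle $i\mapsto i+1$, and set $\zeta=\gamma_0c$. Then $\zeta^4=\gamma_0\gamma_1\gamma_2\gamma_3$ is an involution in both groups $\Gamma_t$, so $\zeta$ has order $8$.

The element $\zeta^4$ acts on $\mathbb T$ as $-1$. Its fixed points are the vertices in $2\matZ^4$, so it preserves no cell of positive dimension. Every point of $\block_t$ lies either in a unique copy of $D$ given by a cube, or else in a unique double of $\cell$. Hence $\langle\zeta\rangle$ acts freely on $\block_t$ and on its set of strands, and
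$$Z_t=\block_t/\langle\zeta\rangle$$
is a piece whose cusps are all strands. Two corners of a square cannot both lie in $2\matZ^4$, so every strand of $Z_t$ has an end on a port isometric to $N_t$. These ports will be our walls.

The port at the origin is $H_t=N_t/\langle\zeta\rangle$. Identify the eight vectors $\pm e_i$ with $\matZ_8$ by writing them as $\zeta^ke_0$. The squares at the origin are the pairs $\{k,k+d\}$ with $d=1,2,3$. So $H_t$ has three cusps, one for each $d$.

\begin{prop} \label{B4:prop}
The manifolds $B_1$ and $B_4$ are realisable.
\end{prop}
\begin{proof}
The double of $Z_\tkl$ is a walled manifold, all of whose cusps are products of a Klein bottle with a circle. Merging them gives $B_1$.

The involution $\mu=\gamma_2\cdot(1\,3)$ satisfies
$$\mu\zeta\mu=\gamma_2\gamma_0\gamma_1c^{-1}=\gamma_0\gamma_1\gamma_2c^3=\zeta^3,$$
so it descends to $H_\tkl$. It acts on $\matZ_8$ as multiplication by $3$, and hence exchanges the cusps $d=1$ and $d=3$. It preserves the square spanned by $e_1$ and $e_3$, exchanges these two corners, and reflects the normal plane. So it acts on the cusp $d=2$ as $h(x,y)=(-x,1-y)$, up to isotopy.

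Twist the double of $Z_\tkl$ at $H_\tkl$ by $\mu$. One cusp becomes $S_h$ and the others are products, so by merging we realise $S_h$. Let $a$ and $b$ be the homology classes of the deck transformations $(x+4,-y)$ and $(x,y+2)$. We have $2b=0$, $h_*b=b$ and $h_*a=b-a$. Thus $H_1(S_h)=\matZ\oplus\matZ_4$, and $S_h=B_4$.
\end{proof}

\begin{prop} \label{B3:prop}
The manifold $B_3$ is realisable.
\end{prop}
\begin{proof}
The involution $\nu=\gamma_1\gamma_3\in\Gamma_\trec$ satisfies $\nu\zeta\nu=\zeta^5$. The groups $\langle\zeta,\nu\rangle$ and $\langle\zeta,\rho\nu\rangle$ have order $16$. Since $(\nu\zeta^k)^2=\zeta^{6k}$, their involutions act on $\mathbb T$ as $-1$ or as $\pm{\rm diag}(1,-1,1,-1)$. These maps preserve no hypercube or cube at the origin, so both groups act freely on $N_\trec$.

Hence $\nu$ and $\rho\nu$ induce free involutions of $H_\trec$. They act on $\matZ_8$ as multiplication by $5$, and so exchange the cusps $d=1$ and $d=3$. They rotate by $\pi$ around the square spanned by $e_0$ and $e_2$, and so act on the cusp $d=2$ as $(x+2,y)$ and $(x+2,-y)$, respectively.

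Double $Z_\trec$ along all its ports except $H_\trec$. Fold one copy of $H_\trec$ by $\nu$ and the other by $\rho\nu$. We get a walled manifold in which one cusp $C$ is a union of two caps and all the others are mapping tori. Merge these into $C$. The maps $(\pm x,\pm y)$ commute with both involutions, so they extend over the caps, and the merges do not change $C$ up to diffeomorphism.

The manifold $C$ is the quotient of $\matR^3$ by the group generated by the maps
$$a=(x+2,y,-z),\qquad a'=(x+2,-y,1-z),\qquad b=(x,y+2,z).$$
It is non-orientable. By the Mayer--Vietoris sequence, its first homology is generated by $a,a',b$ with relations $2a=2a'$ and $2b=0$. This group is $\matZ\oplus\matZ_2^2$, so $C=B_3$.
\end{proof}

\section{Four-manifolds with prescribed cusps} \label{proofs:section}
It remains to put the examples together and to count them.

\subsection{Proof of Theorem \ref{unoriented:teo}}
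By Corollary \ref{E4:cor} and Propositions \ref{E6:prop}, \ref{E3:prop}, \ref{B4:prop} and \ref{B3:prop}, all ten connected flat $3$-manifolds are realisable. By Proposition \ref{union:prop}, so is every non-empty finite union of them. \qed

\subsection{Proof of Theorem \ref{oriented:teo}}
The condition $\eta(F)\in\matZ$ is necessary by (\ref{LR:eqn}).

Every component of an oriented flat $3$-manifold $F$ is $E_6$, or $T(\pm\frac\pi2)$, or of the form $T(\frac{k_i\pi}3)$. Let $k(F)$ be the sum of the integers $k_i$. If $k(F)$ is divisible by $3$, then $F$ is orientably realisable, by Corollary \ref{E4:cor} and Propositions \ref{E6:prop}, \ref{hex:prop} and \ref{union:prop}.

If $k(F)$ is not divisible by $3$, the same argument applies to $F\sqcup T(\pm\frac{2\pi}3)$ for one choice of the sign. Then (\ref{LR:eqn}) shows that $\eta(F)\pm\frac23$ is an integer, so $\eta(F)$ is not. \qed

\subsection{Proof of Theorem \ref{count:teo}}
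We first bound the number of walls in a manifold.

\begin{lemma} \label{walls:lemma}
For each type $t$ there is a constant $K$ such that every hyperbolic four-manifold $M$ contains at most $K\,\Vol(M)$ totally geodesic copies of $N_t$.
\end{lemma}
\begin{proof}
Fix a point of $N_t$ and finitely many loops based there that generate $\pi_1(N_t)$, of length at most $\ell$. Fix a Margulis constant $\varepsilon$. In a copy of $N_t$ inside $M$ these loops generate a non-elementary group, so they are not all contained in the $\varepsilon$-thin part.

Take a maximal $\varepsilon$-separated subset of the thick part. Its cardinality is bounded by a constant times $\Vol(M)$. One of its points lies within distance $\ell+\varepsilon$ of the base point, so the copy of $N_t$ is determined by this point and by a tuple of homotopy classes of loops based there, of length at most $3\ell+2\varepsilon$. At a point of the thick part, a packing argument bounds the number of such classes by a constant.
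\end{proof}

Let $M$ be a walled manifold that realises $F$, orientably in the oriented case, and let $W$ be one of its walls. Take two switches of the type of $W$, and glue the ports $N_j^+$ of the first to the ports $N_j^-$ of the second. We get a connected piece $J$ with four ports, whose insertion has no effect on cusp sections.

Take $2n$ parallel copies of $W$ with the same co-orientation, partition them into $n$ pairs, and insert a copy of $J$ at each pair. The result $M'$ is connected, is oriented if $M$ is, and has cusp section $F$ and volume $\Vol(M)+n\Vol(J)$. There are $(2n-1)!!\geqslant n!$ partitions.

The ports of the copies of $J$ form a sequence of $2n+1$ walls in $M'$. This sequence, with the co-orientation of its first wall, determines the partition: two of its $2n$ steps are paired when they cross the same copy of $J$. By Lemma \ref{walls:lemma}, a given $M'$ has at most $2^{K\Vol(M')}$ possible sets of walls. There are $2(2n+1)$ choices for the first co-oriented wall, and at most three choices for each subsequent wall, which is another port of the copy of $J$ just entered. So at most $A^n$ partitions give the same isometry class, for some constant $A$.

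We obtain at least $n!/A^n$ isometry classes, and by Mostow--Prasad rigidity they are pairwise non-homeomorphic. Their volume is linear in $n$, and the theorem follows. \qed

\end{document}
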